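# A Jessen–Marcinkiewicz–Zygmund Theorem for Commuting Markov Operators and Products of Free Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The powers of a symmetric Markov operator, and the spherical averages of a free group action, satisfy maximal inequalities on $L\log L$ but not on $L^1$. With $d$ independent time parameters, iterating these inequalities gives the class $L(\log L)^d$, one logarithm short of the classical theorem for Cesàro means. We show that this loss disappears for every $d\ge2$. For $d$ commuting symmetric Markov operators, and for every measure-preserving action of a product of $d$ free groups, we prove a weak type $L(\log L)^{d-1}$ maximal inequality. On probability spaces we obtain unrestricted almost everywhere convergence along even times in the same class. The class is optimal, and the inequality is false without commutation. The main tool is a square function estimate for the log-ratio of two orbits in terms of the Hellinger distance between their initial values.

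**Keywords:** maximal inequality, multiparameter ergodic theorem, free group, reverse martingale, Hellinger distance

## 1 Introduction

In multiparameter ergodic theory, several averaging procedures are applied at once, and each runs for its own length of time. The goal is to find the largest class of functions on which the averages converge. The basic object is the maximal function
$$
\mathcal Mf=\sup_{n_1,\dots,n_d\ge0}S^{(1)}_{n_1}\cdots S^{(d)}_{n_d}|f|,
$$
where $S^{(i)}_n$ is the $i$-th averaging operator at time $n$.

The model result is due to Jessen, Marcinkiewicz and Zygmund (1935), who differentiated integrals of $L(\log L)^{d-1}$ functions along rectangles in $\mathbb R^d$. Dunford (1951) and Zygmund (1951) proved ergodic versions. Cairoli (1970) treated martingales, and Fava (1972) proved the weak type $L(\log L)^{d-1}$ inequality for Cesàro means of positive contractions. Hagelstein and Stokolos (2010) showed that Fava's two-parameter bound is sharp. Karagulyan, Lacey and Martirosyan (2022) replaced $d$ by the rank of the family of transformations.

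The classical argument behind the exponent $d-1$ is an iteration. Each of the $d-1$ inner maximal operators costs one logarithm, and the outer one costs nothing because it is of weak type $(1,1)$.

### 1.1 Maximal inequalities without Cesàro averaging

For a symmetric Markov operator $T$, Stein (1961) proved that the even powers $T^{2n}f$ themselves converge almost everywhere when $f\in L^p$, $p>1$. Rota (1962) represented them through a reverse martingale, which gives the class $L\log L$. These results underlie the theory of symmetric diffusion semigroups (Stein, 1970).

Spherical averages on free groups have a parallel history. Nevo and Stein (1994) proved the pointwise theorem in $L^p$, and Bufetov (2002) extended it to $L\log L$.

In both settings the weak type $(1,1)$ inequality is false. Ornstein (1968) showed this for powers. Tao (2015) showed it for free groups, answering a question of Nevo and Stein.

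### 1.2 Several parameters through iteration

Because of these counterexamples, the last step of the classical iteration is unavailable. Iterating the theorems of Rota and Bufetov gives only $L(\log L)^d$. The same scheme has been developed for noncommutative $L^p$ spaces and several free group actions by Skalski (2006). Conde-Alonso, González-Pérez and Parcet (2020) obtained noncommutative endpoint results, including the case where powers of a symmetric operator are combined with a Cesàro mean.

This leaves a basic question. Does the Jessen–Marcinkiewicz–Zygmund theorem hold when none of the factors is a Cesàro mean? The answer is negative for $d=1$. To our knowledge it has not been determined for any $d\ge2$.

### 1.3 Our contribution

We answer the question for all $d\ge2$. There are three parts.

- *Endpoint theorems.* For commuting symmetric Markov operators and for actions of products of free groups, $\mathcal M$ is of weak type $L(\log L)^{d-1}$, and the even averages converge almost everywhere on this class. For operators and semigroups, the constant depends only on $d$.
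- *A mixed square function estimate.* We bound the mixed increments of $\log(1+S^{(1)}_{2n}S^{(2)}_{2n'}f)$ by the entropy of $f$. This costs one logarithm for the two parameters together.
- *Sharpness.* No larger Orlicz class is possible. Unlike Fava's inequality, ours fails for operators that do not commute, so it cannot follow from iterating one-parameter bounds.

### 1.4 Notation and outline

Throughout, $(X,\mu)$ is a $\sigma$-finite standard Borel measure space, and $\mathcal B_+$ is the set of nonnegative functions in $L^1\cap L^\infty$. A *symmetric Markov operator* is given by a probability kernel $T(x,dy)$ such that $\mu(dx)T(x,dy)$ is symmetric. We write $\Phi_k(x)=x\log^k(e+x)$ and $\Delta_mw(n)=w(n+m)-w(n)$. For $f,g\in\mathcal B_+$, put
$$
\mathrm{Ent}(f)=\int\big[(1+f)\log(1+f)-f\big]d\mu,\qquad 
H(f,g)=\int\big(\sqrt{1+f}-\sqrt{1+g}\big)^2d\mu,
$$
and $\theta(f,g)=\log(1+f)-\log(1+g)$. The letter $C$ denotes constants that depend only on $d$ and on the ranks of the free groups involved, if there are any.

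Section 2 states the main theorems. Section 3 gives the estimates behind them, and Section 4 treats sharpness. All proofs are in the Appendix.

## 2 Endpoint Maximal and Pointwise Theorems

### 2.1 A general class of averages

**Definition 2.1 (Radial family).** A *radial family* is a sequence $(S_n)_{n\ge0}$ of one of the following two types.

(a) $S_n=T^n$ for a symmetric Markov operator $T$.

(b) $S_nf(x)$ is the average of $f(\gamma x)$ over the reduced words $\gamma$ of length $n$, for a measure-preserving action of the free group $\mathbb F_r$, $r\ge2$.

In case (b) we write $q=2r-1$. Then $S_0=I$ and
$$
S_1S_n=\frac{q}{q+1}S_{n+1}+\frac1{q+1}S_{n-1},\qquad n\ge1. \tag{1}
$$
In both cases $S_n$ is a symmetric Markov operator and a polynomial in $S_1$.

**Assumption 2.1 (Commutation).** The sequences $S^{(1)},\dots,S^{(d)}$ are radial families on $(X,\mu)$, and the operators $S^{(1)}_1,\dots,S^{(d)}_1$ commute.

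**Example 2.1 (Products of free groups).** Every measure-preserving action of $\mathbb F_{r_1}\times\dots\times\mathbb F_{r_d}$ satisfies Assumption 2.1. The operator $S^{(1)}_{n_1}\cdots S^{(d)}_{n_d}$ averages over a product of spheres. No ergodicity or spectral gap is required.

**Example 2.2 (Reversible chains).** Reversible Markov chains acting on different coordinates of a product space satisfy Assumption 2.1. So do convolutions with symmetric probability measures on a countable abelian group.

### 2.2 Main results

**Theorem 2.1 (Maximal inequality).** *Let $d\ge2$. Under Assumption 2.1, for every measurable $f$ and every $\lambda>0$,*
$$
\mu\{\mathcal Mf>\lambda\}\le C\int\Phi_{d-1}\big(|f|/\lambda\big)\,d\mu. \tag{2}
$$

**Theorem 2.2 (Unrestricted convergence).** *Let $d\ge2$ and $\mu(X)=1$. Under Assumption 2.1, if $\int\Phi_{d-1}(|f|)\,d\mu<\infty$, then $S^{(1)}_{2n_1}\cdots S^{(d)}_{2n_d}f$ converges almost everywhere as $\min_in_i\to\infty$.*

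Even times are needed for convergence, as the flip on a two-point space shows.

**Corollary 2.1 (Semigroups).** *Let $d\ge2$, and let $(P^{(i)}_t)_{t\ge0}$, $1\le i\le d$, be commuting semigroups of symmetric Markov operators. Then (2) holds for the supremum of $P^{(1)}_{t_1}\cdots P^{(d)}_{t_d}|f|$ over all dyadic rational times, with a constant depending only on $d$.*

Indeed, apply Theorem 2.1 to the operators $P^{(i)}_{2^{-k}}$ and let $k\to\infty$. For strongly continuous semigroups and $f\in L^2$, this supremum is the lattice supremum over all real times.

**Remark 2.1.** Corollary 2.1 covers multiparameter heat, Ornstein–Uhlenbeck and hypercube noise semigroups, with constants independent of the dimensions of the factors.

## 3 Mixed Increments and Entropy

### 3.1 Comparing two orbits

Rota's representation controls an orbit along a random path $(X_k)$. A maximal function requires control at a fixed point. We pass from one to the other by reflecting the path about its midpoint. This use of time reversal is related to the forward–backward decomposition of Lyons and Zheng (1988). For free groups we use the non-backtracking chain of Bufetov (2002).

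**Proposition 3.1.** *Let $(S_n)$ be a radial family and $f,g\in\mathcal B_+$. There are nonnegative sequences $(h_i)$ and $(e_i)$, with $\sum_ih_i\le CH(f,g)$ and $\sum_ie_i\le C\,\mathrm{Ent}(f)$, such that for all $n\le n'$,*
$$
\big\|\theta(S_{2n}f,S_{2n}g)-\theta(S_{2n'}f,S_{2n'}g)\big\|_2^2\le\sum_{i=n}^{n'}h_i, \tag{3}
$$
$$
H(S_{2n}f,S_{2n'}f)\le\sum_{i=n}^{n'}e_i. \tag{4}
$$
*Moreover, $z=\sqrt{1+S_{2n}f}-1$ satisfies*
$$
\|z\|_2^2-\|S_1z\|_2^2\le e_n. \tag{5}
$$

### 3.2 Regularity of one orbit

We group increments by their lag $m$ and their position $n$. For $j\ge0$, let $\mathcal C_j$ be the set of pairs $(n,m)$, with $n$ an integer and $m$ a power of two, such that
$$
m=2^j\ \text{ and }\ n\ge2^jm,\qquad\text{or}\qquad m>2^j\ \text{ and }\ 2^jm\le n<2^{j+2}m .
$$
Thus for large $j$ the lag is long in absolute terms, but short compared with $n$. For a sequence $w$, define
$$
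[w]_j^2=\sum_{(n,m)\in\mathcal C_j}\frac{|\Delta_mw(n)|^2}{m}.
$$

**Proposition 3.2.** *Let $(S_n)$ be a radial family and $f,g\in\mathcal B_+$. For every $j\ge0$,*
$$
\int\big[\theta(S_{2\cdot}f,S_{2\cdot}g)\big]_j^2\,d\mu\le C\,H(f,g), \tag{6}
$$
$$
\int\big[\sqrt{1+S_{2\cdot}f}\,\big]_j^2\,d\mu\le C\,2^{-j/3}\,\mathrm{Ent}(f). \tag{7}
$$

The proof of (7) compares the orbit locally with a continuous-time chain, whose Fisher information in the time variable is controlled by entropy dissipation. A continuous-time estimate of this kind appears in Lai, Li and Li (2026, Lemma 3.1). We give a direct proof of the form we need.

### 3.3 Combining the two estimates

For a double sequence $w$, define
$$
[w]_{j,k}^2=\sum_{(n,m)\in\mathcal C_j}\ \sum_{(n',m')\in\mathcal C_k}\frac{|\Delta^{(1)}_m\Delta^{(2)}_{m'}w(n,n')|^2}{mm'},
$$
where the superscript indicates the variable being differenced.

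**Proposition 3.3 (Mixed increments).** *Under Assumption 2.1, let $f\in\mathcal B_+$ and $w(n,n')=\log(1+S^{(1)}_{2n}S^{(2)}_{2n'}f)$. Then*
$$
\int[w]_{j,k}^2\,d\mu\le C\,2^{-\max(j,k)/3}\,\mathrm{Ent}(f).
$$

**Remark 3.1.** The bound (6) has no decay in $j$, so it cannot be summed over scales. With two parameters, its right side is itself a Hellinger increment in the other variable, and this decays by (7). Commutation lets us take the decay from whichever variable has the larger index.

## 4 Sharpness

**Proposition 4.1 (Optimality of the class).** *Let $d\ge2$, and let $\psi\ge0$ be a measurable function on $[0,\infty)$ with $\psi(x)=o(\log^{d-1}x)$ as $x\to\infty$. For each of the types (a) and (b), there are $d$ commuting families of that type on a probability space, and a function $f\ge0$, such that $\int f\psi(f)\,d\mu<\infty$ and*
$$
\limsup_{\min_in_i\to\infty}S^{(1)}_{2n_1}\cdots S^{(d)}_{2n_d}f=\infty\quad\text{a.e.}
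$$
*In case (b) the families come from an action of $\mathbb F_r^d$, for any prescribed $r\ge2$.*

**Proposition 4.2 (Commutation is needed).** *For every $A>0$ there are symmetric Markov operators $T_1,T_2$ on a common space, and $f\ge0$, such that*
$$
\mu\Big\{\sup_{n,n'}T_1^nT_2^{n'}f>1\Big\}>A\int\Phi_1(f)\,d\mu .
$$

## 5 Discussion

For $d\ge2$, the class $L(\log L)^{d-1}$ is the exact threshold for powers of commuting symmetric Markov operators and for spherical averages on products of free groups. It is the same threshold as for Cesàro means, although the corresponding statement is false for $d=1$. The proof separates the maximal function into two terms that each contain a Cesàro mean, and a mixed term that is handled in $L^2$.

We have not determined the optimal class when the times are restricted to a cone. It would also be interesting to treat ball averages on products of rank one Lie groups, where an analogue of the reflection argument is needed.

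## References

Bufetov, A. I. (2002). Convergence of spherical averages for actions of free groups. *Ann. of Math.* 155, 929–944.

Cairoli, R. (1970). Une inégalité pour martingales à indices multiples et ses applications. *Séminaire de Probabilités IV*, 1–27.

Conde-Alonso, J. M., A. M. González-Pérez, and J. Parcet (2020). Noncommutative strong maximals and almost uniform convergence in several directions. arXiv:1910.10551.

Dunford, N. (1951). An individual ergodic theorem for non-commutative transformations. *Acta Sci. Math. (Szeged)* 14, 1–4.

Dunford, N. and J. T. Schwartz (1956). Convergence almost everywhere of operator averages. *J. Rational Mech. Anal.* 5, 129–178.

Fava, N. A. (1972). Weak type inequalities for product operators. *Studia Math.* 42, 271–288.

Hagelstein, P. and A. Stokolos (2010). Weak type inequalities for ergodic strong maximal operators. *Acta Sci. Math. (Szeged)* 76, 427–441.

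Jessen, B., J. Marcinkiewicz, and A. Zygmund (1935). Note on the differentiability of multiple integrals. *Fund. Math.* 25, 217–234.

Karagulyan, G. A., M. T. Lacey, and V. A. Martirosyan (2022). On the convergence of multiple ergodic means. *New York J. Math.* 28, 1448–1462.

Lai, X., B. Li, and J. Li (2026). Optimal orders for Hilbert-valued Littlewood–Paley functions of symmetric semigroups. arXiv:2611.10710.

Lyons, T. J. and W. A. Zheng (1988). A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158, 249–271.

Nevo, A. and E. M. Stein (1994). A generalization of Birkhoff's pointwise ergodic theorem. *Acta Math.* 173, 135–154.

Ornstein, D. (1968). On the pointwise behavior of iterates of a self-adjoint operator. *J. Math. Mech.* 18, 473–477.

Rota, G.-C. (1962). An "Alternierende Verfahren" for general positive operators. *Bull. Amer. Math. Soc.* 68, 95–102.

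Skalski, A. (2006). On a classical scheme in noncommutative multiparameter ergodic theory. arXiv:math/0605299.

Stein, E. M. (1961). On the maximal ergodic theorem. *Proc. Nat. Acad. Sci. USA* 47, 1894–1897.

Stein, E. M. (1970). *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory.* Princeton University Press.

Tao, T. (2015). Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group. *Forum Math. Sigma* 3, e27.

Zygmund, A. (1951). An individual ergodic theorem for non-commutative transformations. *Acta Sci. Math. (Szeged)* 14, 103–110.

## A Proofs

### A.1 Proof for Proposition 3.1

**Step 1: two convexity inequalities.** We treat together two pairs $(B,z)$ of functions on $[0,\infty)^2$:
$$
B(a,b)=\big(\sqrt{1+a}-\sqrt{1+b}\big)^2,\qquad z(a,b)=\log\frac{1+a}{1+b};
$$
$$
B(a,b)=(1+a)\log(1+a)-a,\qquad z(a,b)=\sqrt{1+a}-1 .
$$
For either pair, and any bounded random vector $Y=(a,b)$ with mean $y$,
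$$
\mathbb EB(Y)-B(y)\ge\tfrac14\,\mathbb E\big(z(Y)-z(y)\big)^2. \tag{A.1}
$$
To see this, write $A=1+a$ and $A'=1+b$, with means $A_0$ and $A_0'$. For the first pair, put $\kappa=\sqrt{A_0/A_0'}$ and $\omega=z(Y)-z(y)$. The left side of (A.1) equals
$$
2\sqrt{A_0A_0'}-2\mathbb E\sqrt{AA'}=\mathbb E\Big[\frac A\kappa+\kappa A'-2\sqrt{AA'}\Big]=\mathbb E\Big[\sqrt{AA'}\,\big(2\cosh(\omega/2)-2\big)\Big].
$$
This is at least $\mathbb E\omega^2/4$, because $AA'\ge1$. For the second pair, the left side equals $\mathbb E[A\log(A/A_0)-A+A_0]$, and we use $x\log x-x+1\ge(\sqrt x-1)^2$.

For both pairs, the value of $z$ at an average of finitely many points lies between its smallest and largest values at those points. For the first pair this is the mediant inequality.

**Step 2: increments along a path.** Let $X_0$ have distribution $\mu$. The resulting path measure is $\sigma$-finite, and we write $\mathbb E$ for its integral.

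In case (a), let $(X_k)$ be the Markov chain with kernel $T$, and put $\mathcal F_k=\sigma(X_k,X_{k+1},\dots)$. In case (b), let $s_1,s_2,\dots$ be an independent uniformly random sequence of letters with $s_{k+1}\ne s_k^{-1}$. Put $X_k=s_kX_{k-1}$ and $\mathcal F_k=\sigma(X_k,s_{k+1},s_{k+2},\dots)$. Each $X_k$ then has distribution $\mu$ and is independent of the letters. In both cases $(X_k)$ is stationary, and every finite segment has the same law as its reversal.

Let $Y_k=\mathbb E[(f(X_0),g(X_0))\mid\mathcal F_k]$, a reverse martingale. Put $\delta_k=\mathbb EB(Y_k)-\mathbb EB(Y_{k+1})$ and $\delta_{-1}=0$. Then $\delta_k\ge0$, and $\sum_k\delta_k$ is at most $H(f,g)$ for the first pair and at most $\mathrm{Ent}(f)$ for the second. Applying (A.1) conditionally on $\mathcal F_l$ gives
$$
\mathbb E\big(z(Y_k)-z(Y_l)\big)^2\le4\sum_{i=k}^{l-1}\delta_i,\qquad k<l. \tag{A.2}
$$

Write $z_k=z(S_kf,S_kg)$. We claim that
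$$
\mathbb E\big(z(Y_k)-z_k(X_k)\big)^2\le C\delta_{k-1}. \tag{A.3}
$$
The left side vanishes in case (a), and also when $k=0$. In case (b) with $k\ge1$, let $y_s(x)$ be the average of $(f,g)(\gamma x)$ over the reduced words $\gamma$ of length $k$ whose last letter is $s$. Then
$$
Y_{k-1}=y_{s_k^{-1}}(X_k),\qquad Y_k=\frac1q\sum_{s\ne s_{k+1}}y_s(X_k),\qquad (S_kf,S_kg)=\frac1{q+1}\sum_sy_s .
$$
By Step 1, the difference in (A.3) is at most $\max_{s,s'}|z(y_s)-z(y_{s'})|$ in absolute value, evaluated at $X_k$.

Given $X_k$, the pair $(s_k^{-1},s_{k+1})$ is uniform on the $q(q+1)$ ordered pairs of distinct letters. For distinct $s,s'$, choose a third letter $s''$, and compare both $z(y_s)$ and $z(y_{s'})$ with $z\big(q^{-1}\sum_{t\neq s''}y_t\big)$. This gives
$$
\max_{s,s'}|z(y_s)-z(y_{s'})|^2\le2q(q+1)\,\mathbb E\big[(z(Y_{k-1})-z(Y_k))^2\mid X_k\big].
$$
Now (A.3) follows from (A.2). Combining the two,
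$$
\mathbb E\big(z_k(X_k)-z_l(X_l)\big)^2\le C\sum_{i=k-1}^{l-1}\delta_i,\qquad k<l. \tag{A.4}
$$

**Step 3: reflection.** Let $k=2n<l=2n'$, and let $p=n+n'$ be the midpoint. By reversibility, $(X_l,X_p)$ has the same law as $(X_k,X_p)$. Hence
$$
\begin{aligned}
\|z_k-z_l\|_2&=\|z_k(X_l)-z_l(X_l)\|_2\\
&\le\|z_k(X_l)-z_p(X_p)\|_2+\|z_p(X_p)-z_l(X_l)\|_2\\
&=\|z_k(X_k)-z_p(X_p)\|_2+\|z_p(X_p)-z_l(X_l)\|_2 .
\end{aligned}
$$
Apply (A.4) to both terms. Taking $C(\delta_{2i-1}+\delta_{2i})$ as $h_i$ for the first pair, and as $e_i$ for the second, proves (3) and (4).

Finally, $\mathbb E[z_k(X_k)\mid X_{k+1}]=S_1z_k(X_{k+1})$. Since conditional expectation minimizes squared error,
$$
\|z_k\|_2^2-\|S_1z_k\|_2^2\le\mathbb E\big(z_k(X_k)-z_{k+1}(X_{k+1})\big)^2\le C(\delta_{k-1}+\delta_k).
$$
This proves (5). ∎

### A.2 Proof for Proposition 3.2

We first prove the continuous-time estimate. Let $W$ be a symmetric Markov operator, let $c>0$, and put $P_t=e^{-ct(I-W)}$. Writing $a_x=a(x)$, define
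$$
\mathcal E(a,b)=\frac c2\iint(a_x-a_y)(b_x-b_y)\,\mu(dx)W(x,dy),\qquad D(g)=\mathcal E\big(\sqrt{1+g},\sqrt{1+g}\big).
$$
The functional $D$ is convex, because $(\sqrt a-\sqrt b)^2$ is jointly convex.

**Lemma A.1.** *Let $g\in\mathcal B_+$, $U=1+P_tg$, and $I_g(t)=\int(\partial_tU)^2/U\,d\mu$. Then $I_g$ is nonincreasing. For $L,m>0$ and $t\ge0$,*
$$
\int_0^LsI_g(s)\,ds\le4\int_0^LD(P_sg)\,ds\le\mathrm{Ent}(g),\qquad H(P_tg,P_{t+m}g)\le\frac m4\int_t^{t+m}I_g(s)\,ds .
$$

*Proof.* The generator is bounded, so we may differentiate in $L^1\cap L^\infty$. Put $V=\partial_tU/U$ and $I=I_g$. Then $I=-\mathcal E(U,V)$, and
$$
-I'=2\mathcal E(UV,V)-\mathcal E(U,V^2)=\frac c2\iint(U_x+U_y)(V_x-V_y)^2\,\mu(dx)W(x,dy)\ge0 .
$$
Since $(U_x-U_y)^2\le2(U_x+U_y)(\sqrt{U_x}-\sqrt{U_y})^2$, Cauchy–Schwarz gives $I^2\le2D(P_tg)(-I')$. Therefore
$$
tI\le2D(P_tg)+\tfrac14t^2(-I').
$$
Integration by parts gives $\int_0^Lt^2(-I')\,dt\le2\int_0^LtI\,dt$, and the first inequality follows.

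The second follows from $-\frac d{dt}\mathrm{Ent}(P_tg)=\mathcal E(U,\log U)\ge4D(P_tg)$. The last follows from $\|\partial_t\sqrt U\|_2^2=I/4$ and Cauchy–Schwarz. ∎

**Proof of (6).** For every real $t$,
$$
\sum_{(n,m)\in\mathcal C_j}\frac1m\mathbf 1\{n\le t\le n+m\}\le8. \tag{A.5}
$$
Indeed, each $m$ contributes at most $2$. If $m>2^j$ contributes, then $2^jm\le t\le5\cdot2^jm$, which holds for at most three powers of two. Summing (3) over $\mathcal C_j$ with weights $1/m$ and using (A.5) proves (6).

**Proof of (7). Step 1: a random time change.** Write $u_n=S_{2n}f$, and take $W=S_1^2$. Take $c=1$ in case (a), and $c=(q+1)/(q-1)\le2$ in case (b). By (5),
$$
D(u_n)\le2e_n. \tag{A.6}
$$
We claim that for every integer $b\ge0$,
$$
P_tu_b=\mathbb Eu_{\xi(b,t)},\qquad \xi(b,t)=b+\eta_t+\rho(b,t),\qquad0\le\rho(b,t)\le\rho^*. \tag{A.7}
$$
Here all the variables are integers, $\eta_t$ and $\rho^*$ do not depend on $b$, and
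$$
\mathbb E(\eta_t-t)^2\le2t,\qquad \mathbb E(\rho^*)^2\le C .
$$

Let $\nu_t$ be Poisson with mean $ct$. In case (a), take $\eta_t=\nu_t$ and $\rho^*=0$.

In case (b), let $Z_k$ be an independent random walk from $0$, with steps $+1$ and $-1$ of probabilities $q/(q+1)$ and $1/(q+1)$. Define $J_0=2b$ and $J_{k+1}=|J_k+Z_{k+1}-Z_k|$. By (1), $S_1^kS_{2b}=\mathbb ES_{J_k}$. Also $J_k=2b+Z_k+2\rho_k$, where $\rho_k$ counts reflections at zero. Immediately after a reflection, $2\rho_k=1-2b-Z_k$. Thus $\rho_k\le\rho^*:=1-\inf_kZ_k$, which has a geometric tail. Take $\xi(b,t)=J_{2\nu_t}/2$ and $\eta_t=Z_{2\nu_t}/2$. The variable $\eta_t$ is compound Poisson with mean $t$ and variance at most $ct$. This proves the claim.

**Step 2: the error of the time change.** Fix a power of two $m$, and put $L=\lceil m^{4/3}\rceil\ge m$. Suppose $n=b+t$, where $t$ is an integer with $0\le t\le2L$. Convexity of $H$, (4), (A.7) and Chebyshev's inequality give
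$$
\begin{aligned}
H(u_n,P_tu_b)&\le\sum_ie_i\,\mathbb P\big(|i-n|\le|\eta_t-t|+\rho^*\big)\\
&\le G(n):=\sum_ie_i\min\Big(1,\frac{CL}{(i-n)^2}\Big).
\end{aligned}
$$
Note that $\sum_nG(n)\le C\sqrt L\,\mathrm{Ent}(f)$.

For each $n$, choose $t=\min(n,L)$ and $b=n-t$. Since $\sqrt H$ is a metric,
$$
H(u_n,u_{n+m})\le3G(n)+3G(n+m)+3H(P_tu_b,P_{t+m}u_b). \tag{A.8}
$$

**Step 3: the continuous-time increment.** If $n\ge L$, then $t=L$, and Lemma A.1 gives
$$
H(P_Lu_b,P_{L+m}u_b)\le\frac{m^2}4I_{u_b}(L)\le\frac{2m^2}{L^2}\int_0^LD(P_su_b)\,ds .
$$
For fixed $s$, the map $b\mapsto\xi(b,s)$ takes each value at most $1+\rho^*$ times. Convexity of $D$, (A.6) and (A.7) therefore give
$$
\sum_bD(P_su_b)\le2\,\mathbb E\sum_be_{\xi(b,s)}\le C\,\mathrm{Ent}(f).
$$
So the last terms of (A.8), summed over $n\ge L$, contribute at most $Cm^2L^{-1}\mathrm{Ent}(f)$.

If $n<L$ and $(n,m)\in\mathcal C_j$, then $b=0$ and $n\ge2^jm$. Lemma A.1 gives
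$$
H(P_nf,P_{n+m}f)\le\frac m{4n}\int_n^{n+m}sI_f(s)\,ds\le2^{-j}\int_n^{n+m}sI_f(s)\,ds .
$$

Now sum (A.8) over $\mathcal C_j$ with weights $1/m$. By (A.5) and Lemma A.1,
$$
\sum_{(n,m)\in\mathcal C_j}\frac{H(u_n,u_{n+m})}m\le C\,\mathrm{Ent}(f)\Big[2^{-j}+\sum_{m\ge2^j}\Big(\frac{\sqrt L}m+\frac mL\Big)\Big],
$$
where $m$ runs over powers of two. Each summand on the right is at most $Cm^{-1/3}$. This proves (7). ∎

### A.3 Proof for Proposition 3.3

Fix $(n,m)\in\mathcal C_j$, and put $a=S^{(1)}_{2(n+m)}f$ and $b=S^{(1)}_{2n}f$. By commutation,
$$
\Delta^{(1)}_mw(n,n')=\theta\big(S^{(2)}_{2n'}a,S^{(2)}_{2n'}b\big).
$$
Apply (6) to $S^{(2)}$ and then (7) to $S^{(1)}$:
$$
\int[w]_{j,k}^2\,d\mu\le C\sum_{(n,m)\in\mathcal C_j}\frac1mH\big(S^{(1)}_{2(n+m)}f,S^{(1)}_{2n}f\big)\le C2^{-j/3}\mathrm{Ent}(f).
$$
Exchanging the two families gives the same bound with $k$ in place of $j$. ∎

### A.4 Proof for Theorem 2.1

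We may assume $f\ge0$. For a radial family, write
$$
Mf=\sup_nS_{2n}f,\qquad f^*=\sup_{N\ge1}\frac1N\sum_{i<N}S_1^if .
$$
We use the Hopf–Dunford–Schwartz inequality $\mu\{f^*>\lambda\}\le\|f\|_1/\lambda$ (Dunford and Schwartz, 1956). Put $\Psi_k(x)=x(1+\log x)^k\mathbf 1\{x>1\}$.

**Step 1: reduction to averages and increments.** Let $A_mw(n)=m^{-1}\sum_{k<m}w(n+k)$. Let $\mathcal Aw(n)=A_Nw(n)$, where $N$ is the least power of two exceeding $n$. Telescoping $A_m-A_{2m}$ gives
$$
w(n)-\mathcal Aw(n)=-\sum_{m\le n}\frac1{2m}\sum_{k<m}\Delta_mw(n+k), \tag{A.9}
$$
where $m$ runs over powers of two.

Assign to each such $m$ the index $j=\lfloor\log_2\min(m,n/m)\rfloor$. If $m\le n/m$, then $m=2^j$ and $n\ge2^jm$. Otherwise $m>2^j$ and $2^jm\le n<2^{j+1}m$. In both cases $(n+k,m)\in\mathcal C_j$ for all $0\le k<m$. For fixed $n$, each $j$ is assigned to at most two values of $m$. Applying Cauchy–Schwarz to (A.9), in one variable or in both, yields
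$$
|w-\mathcal Aw|\le\sum_j[w]_j,\qquad|(I-\mathcal A_1)(I-\mathcal A_2)w|\le\sum_{j,k}[w]_{j,k}. \tag{A.10}
$$

For $u_n=S_{2n}f$ we also have
$$
\mathcal Au(n)\le\frac1N\sum_{i<4N}S_if\le34f^*. \tag{A.11}
$$
The second inequality is immediate in case (a). In case (b), start the chain $J$ of Section A.2 at zero. It has nearest-neighbor steps and dominates $Z$, whose drift is at least $1/2$. By Markov's inequality, with probability at least $1/2$ it visits every level below $4N$ by time $16N$. Hence $\sum_{k\le16N}S_1^kf\ge\frac12\sum_{i<4N}S_if$, which proves (A.11).

**Step 2: one parameter.** We record the usual $L\log L$ bound in a form valid on $\sigma$-finite spaces. For $f\in\mathcal B_+$, put $R=\sum_j[\sqrt{1+u}]_j$. By (7), $\|R\|_2^2\le C\,\mathrm{Ent}(f)$. Concavity of the square root, (A.10) and (A.11) give
$$
Mf\le1+68f^*+2R^2 .
$$

For general $f\ge0$, apply this to $f_1=f\mathbf 1\{f>1\}$, using monotone approximation if necessary. We have $Mf\le1+Mf_1$ and $\mathrm{Ent}(f_1)\le2\int\Psi_1(f)$. Also,
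$$
\int(f_1^*-1)_+\le\int_1^\infty\frac2s\int_{\{f_1>s/2\}}f_1\,d\mu\,ds\le2\int\Psi_1(f).
$$
It follows that
$$
\int(Mf-70)_+\le C\int\Psi_1(f). \tag{A.12}
$$

By scaling, $\int(Mf-70\lambda)_+\le C\int_{\{f>\lambda\}}\Psi_1(f)$ for $\lambda\ge1$. For $k\ge1$ we have the elementary inequality
$$
\Psi_k(y/140)\le(y-70)_++k\int_1^\infty(y-70\lambda)_+(1+\log\lambda)^{k-1}\frac{d\lambda}\lambda .
$$
It holds because $y-70\lambda\ge y/140$ when $1\le\lambda\le y/140$. Integrating it at $y=Mf$ gives
$$
\int\Psi_k(Mf/140)\le C\int\Psi_{k+1}(f),\qquad 1\le k\le d. \tag{A.13}
$$

**Step 3: two parameters.** Let $f\in\mathcal B_+$, let $w$ be as in Proposition 3.3, and now put $R=\sum_{j,k}[w]_{j,k}$. Since $\sum_{j,k}2^{-\max(j,k)/6}<\infty$, that proposition gives
$$
\|R\|_2^2\le C\,\mathrm{Ent}(f).
$$
Because $\mathcal A_1\mathcal A_2w\ge0$, (A.10) gives $w\le\mathcal A_1w+\mathcal A_2w+R$. Concavity of the logarithm and (A.11) now give, for all $n,n'$,
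$$
w(n,n')\le\log\big(1+34(M_2f)^{*1}\big)+\log\big(1+34(M_1f)^{*2}\big)+R .
$$
Here $M_i$ and $*i$ refer to the $i$-th family.

The Hopf–Dunford–Schwartz inequality and (A.12) show that
$$
\mu\{(M_2f)^{*1}>71\}\le\int(M_2f-70)_+\le C\int\Psi_1(f),
$$
and the same holds with the indices exchanged. Also $\mu\{R>1\}\le C\,\mathrm{Ent}(f)$. Outside these three sets, $w$ is bounded by an absolute constant.

Write $M_{12}f=\sup_{n,n'}S^{(1)}_{2n}S^{(2)}_{2n'}f$. Passing to $f\mathbf 1\{f>1\}$ as in Step 2, we obtain an absolute constant $\kappa_0$ such that, for all $f\ge0$,
$$
\mu\{M_{12}f>\kappa_0\}\le C\int\Psi_1(f). \tag{A.14}
$$

**Step 4: more parameters and odd times.** The supremum over even times is at most $M_{12}M_3\cdots M_df$. By (A.14) and $d-2$ applications of (A.13), the set where it exceeds $140^{d-2}\kappa_0$ has measure at most $C\int\Psi_{d-1}(f)$. We have $\Psi_{d-1}\le C\Phi_{d-1}$ and $\Phi_{d-1}(2x)\le C\Phi_{d-1}(x)$. Scaling therefore proves (2) for even times.

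On nonnegative functions $S_{2n+1}\le2S_{2n}S_1$, by (1) in case (b). Thus each of the $2^d$ parity patterns reduces to even times, with $f$ replaced by its image under a product of some of the $S^{(i)}_1$. Since $\Phi_{d-1}$ is convex, this replacement does not increase the right side of (2). ∎

### A.5 Proof for Theorem 2.2

We use the one-parameter theorems of Stein (1961) and Nevo and Stein (1994). For a radial family on a probability space and $g\in L^2$, the sequence $S_{2n}g$ converges almost everywhere and in $L^2$ to a limit $\Pi g$, and $\|M|g|\|_2\le C\|g\|_2$.

First let $f\in L^2$. Put
$$
g_{i,N}=\sup_{n\ge N}\big|(S^{(i)}_{2n}-\Pi_i)\Pi_{i+1}\cdots\Pi_df\big| .
$$
By dominated convergence, $g_{i,N}\to0$ in $L^2$ as $N\to\infty$. If all $n_i\ge N$, telescoping gives
$$
\big|S^{(1)}_{2n_1}\cdots S^{(d)}_{2n_d}f-\Pi_1\cdots\Pi_df\big|\le\sum_{i=1}^dM_1\cdots M_{i-1}g_{i,N}.
$$
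The right side decreases in $N$ and tends to zero in $L^2$. Hence it tends to zero almost everywhere.

For general $f$, the averages of $f\mathbf 1\{|f|\le K\}$ converge. The limiting oscillation of the averages of $f$ is therefore at most $2\mathcal M(f\mathbf 1\{|f|>K\})$. By Theorem 2.1 and dominated convergence, this tends to zero in measure as $K\to\infty$. ∎

### A.6 Proof for Proposition 4.1

**Step 1: a finite example.** For every $K$ we construct a radial family on a finite space with the following properties. There are a point $o$ of mass one, disjoint sets $F_0,\dots,F_K$, and integers $n_k\ge k$ such that
$$
\mu(F_k)\ge\beta^k,\qquad S_{2n_k}\mathbf 1_o\ge\tfrac13\beta^{-k}\ \text{ on }F_k. \tag{A.15}
$$
Here $\beta>1$ does not depend on $K$.

In case (b), residual finiteness provides a finite quotient of $\mathbb F_r$ into which the ball of radius $2K$ injects. Use counting measure, let $o$ be the identity, and let $F_k$ be the image of the sphere of radius $2k$. Then (A.15) holds with $n_k=k$ and $\beta=q^2$.

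In case (a), give the point $k$ of $Y=\{0,\dots,K\}$ mass $2^k$. Let $E_k$ average over $\{0,\dots,k\}$ and act as the identity elsewhere. Then $E_kE_l=E_{\max(k,l)}$. Put $T_Y=\sum_kp_kE_k$, where the probabilities $p_k$ are proportional to $\tau^k$, and let $n_k=\lceil\tau^{-k-1/2}\rceil$.

As $\tau\downarrow0$, the maximum of $2n_k$ independent draws from $(p_l)$ equals $k$ with probability tending to one. Thus $T_Y^{2n_k}\to E_k$. Since $E_k\mathbf 1_0(k)=1/(2^{k+1}-1)$, (A.15) holds for small $\tau$, with $o=0$, $F_k=\{k\}$ and $\beta=2$.

**Step 2: products.** We may replace $\psi$ by $\psi+1$. Fix an integer $\ell\ge1$. On the product of $d$ copies of the example, let $f$ equal $\Lambda=3^d\ell\beta^K$ at $(o,\dots,o)$ and zero elsewhere.

Let $E$ be the union of the sets $F_{k_1}\times\dots\times F_{k_d}$ with $\sum_ik_i=K$ and $\min_ik_i\ge\ell$. At each point of $E$, some even average with all $n_i\ge\ell$ is at least $\ell$. For large $K$ we have $\mu(E)\ge c_dK^{d-1}\beta^K$ with $c_d>0$. Hence
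$$
\frac{\mu(E)}{\int f\psi(f)}\ge\frac{c_dK^{d-1}}{3^d\ell\,\psi(\Lambda)}\longrightarrow\infty\qquad(K\to\infty).
$$
Choose $K$ so that this ratio is at least $2^\ell$, and normalize the measure. Denote the resulting function and set by $f_\ell$ and $E_\ell$, and let $\pi_\ell$ be the probability of $E_\ell$.

**Step 3: divergence.** Take the product of $\lceil1/\pi_\ell\rceil$ copies of the $\ell$-th system, over all $\ell$. Use the product kernels in case (a) and the diagonal action in case (b). Let $f$ be the supremum of all the lifted functions $f_\ell$. We have
$$
\sum_\ell\lceil1/\pi_\ell\rceil\int f_\ell\psi(f_\ell)\le\sum_\ell2^{1-\ell}<\infty .
$$
Since $f_\ell\psi(f_\ell)\ge1$ wherever $f_\ell\ne0$, almost every point has only finitely many nonzero lifted functions. Therefore $f$ is finite and $\int f\psi(f)<\infty$.

For each $\ell$, with probability at least $1-e^{-1}$, some copy of the $\ell$-th coordinate lies in $E_\ell$. These events are independent, so almost surely infinitely many occur. The upper limit of the averages of $f$ is thus infinite almost everywhere. ∎

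### A.7 Proof for Proposition 4.2

Ornstein (1968) constructed a symmetric Markov operator $T$ for which $\sup_nT^n$ is not of weak type $(1,1)$. By scaling and truncation, there are $g\in\mathcal B_+$ and $N\ge1$ such that
$$
\mu\Big\{\max_{n\le N}T^ng>6\Big\}\ge A\int g>0 .
$$
Let $G=\sup g$. Fix $K$, and put $\varepsilon_k=2^{k-K}/(2NG)$ for $0\le k\le K$. Our space is the disjoint union of $X_k$ and $X_k'$ over these $k$. Here $X_k$ is a copy of $(X,\mu)$, and $X_k'$ is a copy of $(X,\varepsilon_kg\,d\mu)$. We write $x'\in X_k'$ for the point corresponding to $x\in X_k$.

Define $T_1$ as follows. From $x'$ it moves to $x$. From $x\in X_k$ it moves to $x'$ with probability $\varepsilon_kg(x)$, moves according to $T$ with probability $1-\varepsilon_kG$, and otherwise stays at $x$. This kernel is symmetric. The function $\varphi_k=\varepsilon_k^{-1}\mathbf 1_{X_k'}$ satisfies $T_1\varphi_k=g$ on $X_k$. Hence, on $X_k$,
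$$
T_1^{n+1}\varphi_k\ge(1-\varepsilon_kG)^nT^ng\ge\tfrac12T^ng,\qquad n\le N .
$$

The union of the $X_k'$ is the product of the weighted set $Y$ of Section A.6 with $(X,\varepsilon_0g\,d\mu)$. Let $T_2$ act there as $T_Y$ on the first coordinate, and as the identity on every $X_k$. Take $f=\varphi_0$. By (A.15), $T_2^{2n_k}f\ge\varphi_k/3$ for every $k$.

It follows that $\sup_{n,n'}T_1^nT_2^{n'}f>1$ on a set of measure at least $(K+1)A\int g$. On the other hand,
$$
\int\Phi_1(f)=\log\big(e+2^{K+1}NG\big)\int g .
$$
The ratio of these two quantities tends to $A/\log2>A$ as $K\to\infty$. ∎
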